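\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=1.3in,bottom=1.3in,left=1in,right=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cW{\mathcal{W}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\rd{{\rm d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Id}{id}

\title{A note on contact manifolds with infinitely many exotic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
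\maketitle

\begin{abstract}
We show that every almost Weinstein domain of dimension at least $6$ carries infinitely many pairwise non-symplectomorphic Weinstein structures which fill the same contact manifold and have the same formal data relative to the boundary. This answers a question of Zhou in all of these dimensions. In particular, in every odd dimension $\ge 5$ there is a contact sphere bounding infinitely many different Weinstein balls.
\end{abstract}

\section{Introduction}

A contact manifold may have a single Weinstein filling, as the standard $S^3$ does, or infinitely many. The first examples of the second kind in dimension $3$ are due to Ozbagci and Stipsicz \cite{OS}. In that dimension the fillings can be chosen to be homeomorphic \cite{AEMS} or to be rational homology balls \cite{Ozb}, and the contact manifold can be planar \cite{Bay}. Oba \cite{Oba} found examples in dimensions $4n-1$, and Zhou \cite{Zhou} used spinal open books \cite{LVW} to obtain examples in every odd dimension $\ge 3$. Lazarev \cite{Laz} showed that in dimension $\ge 5$ any almost Weinstein fillable almost contact class contains contact structures with an arbitrarily large finite number of fillings. In all of these results the fillings are told apart by their smooth topology.

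Zhou \cite[Question 1.2]{Zhou} asked whether a contact manifold can have infinitely many different fillings with the same formal data relative to the boundary. The closest earlier result we know is due to Kartal \cite{Kar}. He found \emph{pairs} of diffeomorphic Weinstein fillings, built from bundles over the punctured torus, with inequivalent wrapped Fukaya categories, and he suggested that an extension of his method should give infinite families.

In this note, we show that the answer is yes in every dimension $\ge 6$, and that the formal data can be prescribed arbitrarily. An \emph{almost Weinstein domain} is a compact connected almost complex manifold $(W^{2n},J)$ which has a handle decomposition with handles of index at most $n$.

\begin{theorem}\label{thm:main}
Let $(W,J)$ be an almost Weinstein domain of dimension $2n\ge 6$. Then there are infinitely many Weinstein structures on $W$ such that
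\begin{enumerate}[(1)]
\item they all induce the same contact structure on $\partial W$;
\item their almost complex structures are homotopic to $J$, and are homotopic to one another relative to $\partial W$;
\item their completions are pairwise not symplectomorphic.
\end{enumerate}
\end{theorem}

The essential case is the ball, where no topology is available at all.

\begin{corollary}\label{cor:ball}
For every $n\ge 3$, the standard almost contact class on $S^{2n-1}$ contains a contact structure with infinitely many pairwise non-symplectomorphic Weinstein fillings diffeomorphic to the ball.
\end{corollary}

The bound on the dimension in both statements is sharp, since the only fillable contact structure on $S^3$ is the standard one and its Weinstein filling is unique, see \cite[Chapter 16]{CE}.

As in \cite{Kar,Zhou}, the fillings come from a symplectic fibration over a surface and a compactly supported symplectomorphism $\phi$ of the fiber. A bundle over the punctured torus inherits middle-dimensional homology from its fiber, and attaching handles cannot remove it. We work over an annulus instead, with a monodromy $\psi$ such that $\psi_*-\Id$ is invertible. Mapping tori of this type underlie McLean's exotic Stein structures on $\R^{2n}$ \cite{McL}. If $\phi$ commutes with $\psi$, then applying $\phi$ over one boundary circle only is a contactomorphism, and we use its powers to reglue a fixed cobordism. This cobordism is made of pieces which add no middle-dimensional homology and yet support modules over the wrapped Fukaya category. Such modules have Euler characteristic zero, a phenomenon familiar from the work of Abouzaid and Seidel \cite{AS}. Flexible handles then turn each domain into a ball. The balls are distinguished by the least size of an indecomposable module which reaches both ends of the annulus.

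Our argument leaves two cases open. The contact spheres in Corollary \ref{cor:ball} are not standard, as fillings of the standard sphere have vanishing symplectic cohomology \cite{SeiB}. Moreover, we prove nothing in dimension $4$, see \cite{Iida} for recent related work.

\begin{question}
Is there a contact $3$-manifold with infinitely many pairwise non-symplectomorphic Weinstein fillings which have the same formal data relative to the boundary?
\end{question}

\section{Proof}

Throughout, $n\ge 3$ and $m=n-1$.

\subsection{The invariant}
Wrapped Fukaya categories $\cW$ are $\Z/2$-graded and defined over $\C$ with trivial background class, so no assumption on $c_1$ is needed. For a Weinstein manifold or sector $U$, let $\cP(U)$ be the category of \emph{proper modules}, i.e.\ contravariant functors from $\cW(U)$ to complexes with finite-dimensional cohomology. The symbols $\Hom(A,B)$ and $A(K)=\Hom(K,A)$ denote total cohomology. Since $\cW(U)$ is smooth \cite[Corollary 1.19]{GPS}, proper modules are perfect and $\Hom$ between them is finite-dimensional. Hence each of them is a finite sum of indecomposables. A \emph{family} is a functor $\cH$ with values in perfect complexes over $\C[z^{\pm1}]$. Its fibers $\cH_z$ are proper modules. We use the following known facts.

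\begin{enumerate}[(W1)]
\item If $U$ is glued from Weinstein sectors $U_1,U_2$ along a Weinstein manifold $F$, then $\cP(U)$ is the homotopy fiber product $\cP(U_1)\times_{\cP(F)}\cP(U_2)$, and likewise for families \cite[Theorems 1.28 and 1.35]{GPS}.

\item Let $\C_3$ be the plane with three stops. Then $\cP(F\times\C_3)$ is the category of exact triangles in $\cP(F)$, and the restrictions to the three boundary components are the three terms \cite[Theorem 1.5]{GPS}. For a compact spin manifold $N$, $\cP(T^*N)$ is the category of local systems of finite complexes on $N$, compatibly with restriction to $\partial N$ \cite[\S 6]{GPSm}. For such a local system $M$, we write $\dim M$ for the dimension of the cohomology of a stalk.

\item Let $L$ be a Lagrangian $m$-sphere in a Weinstein domain $V$. For a local system $M$ on $L$, let $L\otimes M\in\cP(V)$ be its pull-back under the Viterbo functor $\cW(V)\to\cW(T^*L)$. The pull-back is fully faithful, $L\otimes\C\cong L$, and $L\otimes M$ vanishes on Lagrangians disjoint from $L$. Shrinking a stop from $V$ to a neighborhood of $L$ amounts to gluing on a sector with proper modules $\cP(T^*L)$, whose two boundary restrictions are $M\mapsto L\otimes M$ and $M\mapsto M$. The same holds for disjoint unions of spheres. See \cite[\S 11]{GPS} and \cite{Syl}.

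\item Attaching a flexible cobordism does not change $\cW$ up to Morita equivalence. Indeed, the Viterbo functor is the quotient by the cocores of the new critical handles \cite[Corollary 1.29 and \S 11]{GPS}, and cocores of handles with loose attaching spheres are zero objects \cite{BEE}, \cite[\S 6]{EGL}. A flexible domain has $\cW=0$, as its symplectic cohomology vanishes \cite{MS}.

\item Weinstein domains with symplectomorphic completions have Morita equivalent wrapped categories. The symplectomorphism may be assumed exact \cite[Theorem 11.2]{CE}, and this case is treated in \cite{HS}. It also follows by nesting rescaled copies of the two domains, since pull-back along a Viterbo functor between Weinstein domains is fully faithful \cite{Syl}.
\end{enumerate}

\begin{definition}\label{def:d}
Let $W$ be a Weinstein domain. A module $H\in\cP(W)$ is \emph{displaceable} if there is a family $\cH$ with $\cH_1\cong H$ and $\Hom(H,\cH_z)=0$ for some $z$. A module $E\in \cP(W)$ is \emph{dominant} if every $H\in\cP(W)$ with $\Hom(H,E)=0$ is displaceable. We set
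$$d(W)=\inf\{\dim\Hom(E,E)\mid E\in\cP(W)\text{ is indecomposable and dominant}\}.$$
\end{definition}

This number depends only on the Morita class of $\cW(W)$. By (W5), it is an invariant of the completion of $W$ up to symplectomorphism.

\subsection{The fiber}
Let $\zeta=e^{\pi i/3}$ and let $V$ be the $D_4$ Milnor fiber
$$V=\left\{x_1^2+\dots+x_{m-1}^2+\tfrac12(3w-w^3)=y^3\right\}\subset\C^{m+1}.$$
It has the automorphism $\psi(x_1,x_2,\dots,x_{m-1},w,y)=(-x_1,x_2,\dots,x_{m-1},w,\zeta^2y)$ of order $6$. We view $V$ as a Weinstein domain with a $\psi$-invariant Liouville form $\lambda$, so that $\Z/6$ acts on $\cP(V)$. As usual \cite[\S 19]{Sei}, we treat $\pi=y$ as an exact Lefschetz fibration. Its critical values are $\zeta^r$, $r\in\Z/6$. The vanishing cycle along the segment from $0$ to $\zeta^r$ depends only on the parity of $r$. The two vanishing cycles are the standard spheres in the $A_2$ Milnor fiber $\pi^{-1}(0)$, and meet transversely in one point.

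Let $\Delta_r$ be the thimble over the ray going radially outwards from $\zeta^r$, and let $L_r$ be the matching sphere over the chord from $\zeta^r$ to $\zeta^{r+2}$. Up to isotopy, $\psi$ sends $\Delta_r$ to $\Delta_{r+2}$ and $L_r$ to $L_{r+2}$. We have $L_0\cap L_3=\emptyset$, and $L_r\cap\Delta_s=\emptyset$ if $r-s$ is odd. Let $\tau_r$ be the Dehn--Seidel twist along $L_r$ and put
$$\phi=\tau_0\circ\tau_2 .$$

\begin{lemma}\label{lemma:fiber}
The map $\psi_*-\Id$ is invertible on $H_m(V;\Z)$. The sphere $\tau_0(L_2)$ is isotopic to $L_4$, and $\psi\phi\psi^{-1}$ is isotopic to $\phi$ through compactly supported exact symplectomorphisms.
\end{lemma}
\begin{proof}
The group $H_m(V)$ consists of the combinations of the six thimbles over the segments $[0,\zeta^r]$ whose even and odd coefficients each sum to zero. The rotation $\varrho\colon y\mapsto\zeta^2y$ permutes these thimbles, so $1+\varrho_*+\varrho_*^2=0$ on $H_m(V)$. The reflection in $x_1$ reverses the orientation of each thimble. Hence $\psi_*=-\varrho_*$, and $\psi_*-\Id=\psi_*^2$ is invertible.

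The chords of $L_0,L_2,L_4$ bound a triangle with no critical value inside. A twist along a matching sphere acts on matching spheres as the half twist acts on their paths \cite[(16h)]{Sei}. So $\tau_0(L_2)\simeq L_4$ and $\tau_2(L_4)\simeq L_0$ as framed spheres. The latter gives $\tau_0\tau_2\simeq\tau_2\tau_4\simeq\psi\phi\psi^{-1}$.
\end{proof}

Let $T_rA=\Cone(\Hom(L_r,A)\otimes L_r\to A)$ be the algebraic twist and $T=T_0T_2$. In $\cW(V)$ we have
\begin{equation}\label{eq:twist}
\phi^kL_r\cong T^kL_r,\qquad \phi^k\Delta_r\cong T^k\Delta_r .
\end{equation}
For closed Lagrangians this is \cite[Corollary 17.17]{Sei}. For $\Delta_r$, close it up to a sphere by attaching a handle to $V$ along $\partial\Delta_r$ and apply the Viterbo functor, which commutes with $T$.

We call $A\in\cP(V)$ \emph{even} if $A(\Delta_r)=0$ for all odd $r$, and \emph{odd} if $A(\Delta_r)=0$ for all even $r$. Both classes are closed under cones and under $\psi$, and $L_r\otimes M$ has the parity of $r$. The $\Delta_r$ generate $\cW(V)$ \cite[Corollary 1.17]{GPS}, so a module which is both even and odd is zero.

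\begin{lemma}\label{lemma:odd}
If $A$ and $T^jA$ are both odd for some $j\ge1$, then $A=0$.
\end{lemma}
\begin{proof}
The cone of the natural map $A\to T_2A\to T_0T_2A\to\dots\to T^jA$ is built from $L_0$ and $L_2$, so it is even. It is also odd, hence the composite is an isomorphism. Then $A\to T_2A$ is split injective, so the evaluation $\Hom(L_2,A)\otimes L_2\to A$ vanishes and $\Hom(L_2,A)=0$. Thus the first map is an isomorphism, and the same argument for the second gives $\Hom(L_0,A)=0$. Since $L_4\cong T_0L_2$, also $\Hom(L_4,A)=0$.

The sphere $L_r$ is the cone of a map between $\Delta_r$ and the thimble obtained by mutating $\Delta_{r+2}$ across $\Delta_{r+1}$ \cite[\S 18]{Sei}. The vanishing cycles involved in this mutation meet once. Hence $L_r$ is an iterated cone of one shifted copy each of $\Delta_r,\Delta_{r+1},\Delta_{r+2}$. For even $r$ and odd $A$, this gives $\dim A(\Delta_{r+1})=\dim\Hom(L_r,A)=0$. So $A$ is also even.
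\end{proof}

\begin{lemma}\label{lemma:finite}
For every $c$, there are only finitely many $k$ for which there exists a nonzero $A\in\cP(V)$ such that $T^{-k}A$ is odd and $\dim A(\Delta_r)\le c$ for all $r$.
\end{lemma}
\begin{proof}
The category $\cW(V)$ is a localization of the Fukaya--Seidel category of $\pi$, which is generated by the directed collection $\Delta_0,\dots,\Delta_5$. A minimal module over this collection with $\dim A(\Delta_r)\le c$ is given by finitely many structure constants satisfying polynomial equations. So the nonzero $A\in\cP(V)$ obeying this bound are parametrized by a subset $\mathcal Z$ of a finite union of affine varieties.

Let $\mathcal Z_k\subset\mathcal Z$ be the locus where $T^{-k}A$ is odd, i.e.\ where $A(T^k\Delta_r)=0$ for even $r$. Each $T^k\Delta_r$ is a finite twisted complex of thimbles, so $\mathcal Z_k$ is Zariski open in $\mathcal Z$. By Lemma \ref{lemma:odd}, the $\mathcal Z_k$ are pairwise disjoint. The space $\mathcal Z$ is Noetherian, and each of its finitely many irreducible components meets at most one $\mathcal Z_k$.
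\end{proof}

\subsection{A substitute for a critical handle}
Let $N$ be the complement of four open balls in
$$(S^1\times S^{n-1})\,\#\,(S^1\times S^{n-1})\,\#\,(\mathbb{RP}^3\times T^{n-3}),$$
with boundary spheres $S,S_1,S_2,S_3$. It is stably parallelizable. Let $\sigma\in\pi_1(N)$ be the element of order $2$ coming from $\mathbb{RP}^3$, and let $\epsilon$ be a rank one local system on $N$ with monodromy $-1$ along $\sigma$. Glue the three boundary components of $T^*S^{n-1}\times\C_3$ to $T^*N$ along $S_1,S_2,S_3$, using isometries of degrees $1,1,-1$. The result is a Weinstein sector $P$ with boundary $T^*S$.

By (W1) and (W2), an object of $\cP(P)$ is a local system $M$ on $N$ together with an exact triangle on $S^{n-1}$ whose terms are, up to shifts, the restrictions of $M$ to $S_1,S_2,S_3$. It is zero if $M=0$.

\begin{lemma}\label{lemma:cap}
\begin{enumerate}[(1)]
\item $H^n(P,S;\Z)=0$.
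\item For any finite-dimensional graded vector space $Q$, the local system $M=Q\oplus(Q\otimes\epsilon)[1]$ underlies an object of $\cP(P)$.
\item Let $Z$ be obtained by gluing $P$ to a Weinstein sector, and let $E,E'\in\cP(Z)$ restrict to the local systems $M,M'$ on $N$. Then $\dim\Hom(E,E')\ge\dim M\cdot\dim M'$.
\item In the situation of (3), $E$ is not displaceable if $M=\C\oplus\epsilon[1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sector $P$ retracts to the union of $N$ and the product of $S^{n-1}$ with a tripod. So $H^n(P,S)$ is the cokernel of $H^{n-1}(S^{n-1})\to H^n(N,\partial N)=\Z$, which is multiplication by $1+1-1$.

(2) On each boundary sphere, $M$ is constant with stalk $Q\oplus Q[1]$, which is invariant under the shift. The sum of the triangles
$$Q\to Q\to 0,\qquad 0\to Q[1]\to Q[1],\qquad Q[1]\to 0\to Q[2]=Q$$
has all three terms isomorphic to $Q\oplus Q[1]$.

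(3) Let $N_0\subset N$ be the punctured copy of $(S^1\times S^{n-1})\#(S^1\times S^{n-1})$, and let $G$ be the local system of morphisms from $M$ to $M'$. Cutting along $\partial N_0$ gives a long exact sequence
$$\dots\to\Hom(E,E')\to H^*(N_0;G)\oplus\Hom(E|_{\rm rest},E'|_{\rm rest})\to H^*(\partial N_0;G)\to\cdots.$$
As $N_0$ is homotopy equivalent to a wedge of four spheres, $C^*(N_0;G)$ is the cone of a map between a stalk of $G$ and a sum of four shifted stalks. So $\dim H^*(N_0;G)\ge3\dim G$. As $\partial N_0$ is a sphere, $\dim H^*(\partial N_0;G)\le2\dim G$. Hence $\dim\Hom(E,E')\ge\dim G$.

(4) Let $\cH$ be a family with $\cH_1\cong E$. Its stalk on $N$ is a perfect complex over $\C[z^{\pm1}]$, which splits into the two eigensummands of $\sigma$. The Euler characteristics of their fibers do not depend on $z$, and at $z=1$ they are $1$ and $-1$. So $\cH_z$ is nonzero on $N$ for every $z$, and $\Hom(E,\cH_z)\neq0$ by (3).
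\end{proof}

\subsection{The fillings}
Let $X$ be the $V$-bundle over the annulus with monodromy $\psi$,
$$X=\big(V\times[-R,R]\times\R\big)\big/\,(v,p,q)\sim(\psi(v),p,q+1),$$
with Liouville form $\lambda+p\,\rd q$ and rounded corners. It is Weinstein, being deformation equivalent to the affine variety $(V\times\C^*)/(\Z/6)$, and up to deformation it does not depend on $R$. Its boundary contains the Weinstein hypersurfaces $V_\pm=V\times\{\pm R\}\times\{0\}$.

For $k\ge0$, let $Z_k$ be obtained by gluing three copies of $P$ to $X$ along neighborhoods of the Legendrian lifts of
$$\phi^kL_1\subset V_+,\qquad L_0\subset V_-,\qquad L_3\subset V_- .$$
We parametrize $\phi^kL_1$ by composing $\phi^k$ with a fixed parametrization of $L_1$. Then $Z_k$ is a Weinstein domain, whose contact boundary depends only on $\partial X$ with this parametrized Legendrian link, up to contactomorphism \cite{Avd}, \cite[\S 3]{Eli}.

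\begin{lemma}\label{lemma:boundary}
The contact manifold $Y=\partial Z_k$ does not depend on $k$, and $H^n(Z_k;\Z)=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:fiber}, there is a smooth family $\phi_q$, $q\in\R$, of compactly supported exact symplectomorphisms with $\phi_q=\phi^k$ near $q=0$ and $\phi_{q+1}=\psi\phi_q\psi^{-1}$. It defines a diffeomorphism $g(v,q)=(\phi_q(v),q)$ of the face $\{p=R\}$, which is the identity near the boundary of the face. Put $\eta=\lambda+R\,\rd q$. Then $g^*\eta=\eta+\rd_Vh_q+a_q\,\rd q$ for compactly supported functions $h_q,a_q$ independent of $R$. For large $R$, the forms $\eta_s=(1-s)\eta+s\,g^*\eta$, $s\in[0,1]$, are therefore contact.

Write $\lambda|_{L_1}=\rd\ell$. For large $R$, the spheres $\{(v,-(\ell+sh_0)(v)/R)\mid v\in L_1\}$ are Legendrian for $\eta_s$. At $s=0$ this is the lift of $L_1$, and $g$ maps the sphere at $s=1$ to the lift of $\phi^kL_1$. Gray stability and Legendrian isotopy extension give a contactomorphism of $\partial X$, supported in $\{p=R\}$, which takes the first lift to the second as parametrized spheres. It fixes the lifts of $L_0$ and $L_3$. This proves the first claim.

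The group $H^n(X)$ is the cokernel of $\psi^*-\Id$ on $H^m(V)$, which vanishes by Lemma \ref{lemma:fiber}. Moreover $H^n(Z_k,X)=H^n(P,S)^{\oplus3}=0$ by Lemma \ref{lemma:cap}.
\end{proof}

\begin{lemma}\label{lemma:ball}
There is a flexible Weinstein cobordism $C$ with $\partial_-C=Y$ such that $B_k=Z_k\cup C$ is diffeomorphic to the ball for every $k$.
\end{lemma}
\begin{proof}
Since $V$ is cut out by a $\psi$-invariant equation, the complex bundle $TX$ is stably pulled back from the circle, hence stably trivial. The other pieces of $Z_0$ are stably trivial as well. The obstruction to matching the trivializations along the gluing spheres lies in $H^n(Z_0;\pi_{n-1}U)=0$. We fix a stable complex trivialization of $TZ_0$.

For a $2n$-dimensional handlebody with handles of index $\le n$, each class in $\pi_j$ with $j\le n-1$ is represented by an embedded sphere in the boundary. This sphere can be framed so that the stable trivialization extends over the corresponding handle \cite[\S 6]{KM}. We first attach handles of index $2,\dots,n-1$ in this way to make $Z_0$ $(n-2)$-connected. The group $H^n$ remains zero, so $H_n=0$ and $H_{n-1}=\pi_{n-1}$ is free. Attaching $n$-handles along a basis of $H_{n-1}$ produces a contractible manifold. Let $C$ be the union of all these handles. Its stable complex structure reduces to an almost complex structure extending the one along $Y$, because the handles have index $\le n$. By \cite[Theorem 13.1]{CE}, $C$ is a flexible Weinstein cobordism.

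Now let $k$ be arbitrary. We have $\pi_1(B_k)=\pi_1(\partial_+C)=\pi_1(B_0)=1$. By Lemma \ref{lemma:boundary}, $H_j(B_k,C)=H_j(Z_k,Y)=H^{2n-j}(Z_k)=0$ for $j\le n$. So $H_j(B_k)=H_j(C)=H_j(B_0)$ for $j<n$. The group $H_n(B_k)$ is free and $\chi(B_k)=\chi(B_0)$, so it vanishes. Thus $B_k$ is contractible with simply connected boundary, and it is a ball by the $h$-cobordism theorem.
\end{proof}

\subsection{Modules over the fillings}
The domain $X$ with stops $V_\pm$ is glued from two copies of $V\times\C_3$ along two copies of $V$, once by the identity and once by $\psi$. Shifts and signs in the gluing functors play no role below and we suppress them. By (W1)--(W3), an object $E\in\cP(Z_k)$ consists of
\begin{itemize}
\item modules $E_0,E_1\in\cP(V)$ with even morphisms $\alpha\colon E_0\to E_1$ and $\beta\colon\psi E_0\to E_1$;
\item three objects of $\cP(P)$, whose restrictions to $S$ we denote by $M_1,M_0,M_3$;
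\item isomorphisms
\begin{equation}\label{eq:cones}
\Cone\alpha\cong\phi^kL_1\otimes M_1,\qquad \Cone\beta\cong (L_0\otimes M_0)\oplus(L_3\otimes M_3).
\end{equation}
\end{itemize}
In particular, $\alpha$ is invertible if and only if $M_1=0$, and $\beta$ is invertible if and only if $M_0=M_3=0$.

Suppose that $E,E'\in\cP(Z_k)$ have $\beta$ and $\alpha'$ invertible. Then the copies of $P$ and the cones contribute nothing to $\Hom(E,E')$, which is therefore computed by the fiber of
\begin{align*}
\hom(E_0,E_0')\oplus\hom(E_1,E_1')&\to\hom(E_0,E_1')\oplus\hom(\psi E_0,E_1'),\\
(u_0,u_1)&\mapsto(\alpha'u_0-u_1\alpha,\ \beta'\psi(u_0)-u_1\beta).
\end{align*}
Eliminating $u_1$, we see that $\Hom(E,E')=0$ if and only if $\Id-\Theta$ is invertible on $\Hom(E_0,E_0')$, where
\begin{equation}\label{eq:theta}
\Theta(u)=(\alpha')^{-1}\beta'\,\psi(u)\,\beta^{-1}\alpha .
\end{equation}

\begin{lemma}\label{lemma:dominant}
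If $M_0,M_1,M_3$ are all nonzero, then $E$ is dominant. If $\alpha$ or $\beta$ is invertible, then $E$ is not dominant.
\end{lemma}
\begin{proof}
In the first case, let $\Hom(H,E)=0$. By Lemma \ref{lemma:cap}(3), $H$ vanishes on the three copies of $P$, so both of its structure maps are invertible. Multiplying the second map by $z$ defines a family $\cH$ with $\cH_1=H$. The operator \eqref{eq:theta} for the pair $(H,\cH_z)$ is $z$ times a fixed operator on a finite-dimensional space. Hence $\Hom(H,\cH_z)=0$ for generic $z$, and $H$ is displaceable.

Next suppose that the map $\alpha$ of $E$ is invertible. Put $K=\phi^kL_1$ and
$$H_0=\bigoplus_{j=0}^5\psi^jK,\qquad H_1=\psi H_0=\bigoplus_{j=1}^6\psi^jK .$$
Let $\beta_H=\Id$, and let $\alpha_H$ be the identity on the summands with $1\le j\le5$ and zero on the summand $j=0$. Then $\Cone\alpha_H\cong K\oplus K[1]$. By Lemma \ref{lemma:cap}(2), these data extend to a module $H\in\cP(Z_k)$ using the local system $\C\oplus\epsilon[1]$ on the first copy of $N$. It is not displaceable by Lemma \ref{lemma:cap}(4). For $\nu=\beta_H^{-1}\alpha_H$ we have $\psi^5(\nu)\cdots\psi(\nu)\nu=0$. So the operator \eqref{eq:theta} for the pair $(H,E)$ is nilpotent, and $\Hom(H,E)=0$. Hence $E$ is not dominant. If $\beta$ is invertible, the same argument applies with $L_0$ in place of $K$ and the roles of the two maps exchanged.
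\end{proof}

For $E\in\cP(Z_k)$, put $\tilde E_i=\bigoplus_{j\in\Z/6}\psi^jE_i$. The translates of $\alpha$ and $\beta$ give two maps $\tilde\alpha,\tilde\beta\colon\tilde E_0\to\tilde E_1$, and we set
$$A_t=\Cone(\tilde\alpha-t\tilde\beta)\quad(t\in\C),\qquad A_\infty=\Cone\tilde\beta .$$
For $K\in\cW(V)$, the number $\dim A_t(K)$ is determined by the rank of a pencil of linear maps. Hence
\begin{equation}\label{eq:semi}
\dim A_t(K)\le\dim A_s(K)\quad\text{for all }s\in\C\cup\{\infty\}\text{ and all but finitely many }t .
\end{equation}
We call $E$ \emph{global} if $A_t\ne0$ for all $t$. Otherwise $A_t=0$ for all but finitely many $t$.

\begin{lemma}\label{lemma:split}
If $E$ is indecomposable and not global, then $\alpha$ or $\beta$ is invertible.
\end{lemma}
\begin{proof}
Let $\cO$ be the orbit category of the homotopy category of $\cP(V)$, with morphisms $\cO(A,B)=\bigoplus_{j\in\Z/6}\Hom^{\rm even}(\psi^jA,B)$. We call $j$ the weight. Then $\alpha,\beta\in\cO(E_0,E_1)$ have weights $0$ and $1$. Composition with $\alpha-t\beta$ on $\cO(A,E_0)=\Hom^{\rm even}(A,\tilde E_0)$ is composition with $\tilde\alpha-t\tilde\beta$. So $\alpha-t\beta$ is invertible in $\cO$ whenever $A_t=0$.

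Choose $t_0\ne0$ such that $\gamma=\alpha-t_0\beta$ is invertible. Put $\theta=\gamma^{-1}\alpha$, so that $\gamma^{-1}\beta=(\theta-1)/t_0$. In the finite-dimensional algebra $\C[\theta]$, let $e_0$ be the idempotent of the generalized eigenvalue $0$, and put $e_1=\gamma e_0\gamma^{-1}$. Then $\alpha e_0=e_1\alpha$ and $\beta e_0=e_1\beta$. Moreover, $\beta$ is invertible between the images of $e_0$ and $e_1$, and $\alpha$ is invertible between the complementary summands. Computing on these summands gives the usual formulas for Riesz projections,
$$e_0=-\Res_{t=0}(\alpha-t\beta)^{-1}\beta\,\rd t,\qquad e_1=-\Res_{t=0}\beta(\alpha-t\beta)^{-1}\rd t .$$
The automorphism of $\cO$ which multiplies weight $j$ by $\zeta^j$ acts on these expressions as the substitution $t\mapsto\zeta t$, so it fixes the residues. Thus $e_0$ and $e_1$ have weight $0$, i.e.\ they are idempotents in the homotopy category of $\cP(V)$.

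It follows that $(E_0,E_1,\alpha,\beta)$ is the sum of an object with $\beta$ invertible and an object with $\alpha$ invertible. The first summand carries all of $\Cone\alpha$ and the second all of $\Cone\beta$. So we may assign the copy of $P$ over $V_+$ to the first and the two copies over $V_-$ to the second. This splits $E$ in $\cP(Z_k)$, and one summand must vanish.
\end{proof}

\begin{lemma}\label{lemma:exist}
For every $k\ge 0$, the category $\cP(Z_k)$ contains an indecomposable global module.
\end{lemma}
\begin{proof}
By \eqref{eq:twist}, there are maps $0=K_0\to K_1\to\dots\to K_l=\phi^kL_1$ in $\cP(V)$ whose cones $C_j=\Cone(K_{j-1}\to K_j)$ are shifts of $L_0$, $L_1$ or $L_2$. Recall that $\psi^jL_r\cong L_{r+2j}$ up to shift. After inserting identity maps, we may assume that $6$ divides $l$ and that each $\psi^jC_j$ is zero or a shift of $L_0$ or $L_3$. Put
$$E_0=\bigoplus_{j=1}^{l-1}\psi^jK_j,\qquad E_1=\bigoplus_{j=1}^{l}\psi^jK_j .$$
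Let $\alpha$ be the inclusion and let $\beta$ be the sum of the maps $\psi^{j+1}(K_j\to K_{j+1})$. Then $\Cone\alpha\cong\phi^kL_1$ and $\Cone\beta\cong\bigoplus_j\psi^jC_j$.

The sum of this object and its shift satisfies \eqref{eq:cones} with constant local systems of the form $Q\oplus Q[1]$. By Lemma \ref{lemma:cap}(2) it extends to an object of $\cP(Z_k)$. It is global, because $\tilde E_1$ is the sum of $\tilde E_0$ and a nonzero module, and so is not isomorphic to $\tilde E_0$. Therefore one of its indecomposable summands is global.
\end{proof}

\begin{proposition}\label{prop:d}
The number $d(Z_k)$ is finite for $k\ge1$, and $d(Z_k)\to\infty$ as $k\to\infty$.
\end{proposition}
\begin{proof}
Let $E\in\cP(Z_k)$ be global. By \eqref{eq:cones},
$$A_0\cong\bigoplus_{j\in\Z/6}\psi^j(\phi^kL_1\otimes M_1),\qquad A_\infty\cong\bigoplus_{j\in\Z/6}\psi^j\big((L_0\otimes M_0)\oplus(L_3\otimes M_3)\big).$$
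For even $r$, the Lagrangian $\psi^{-j}\phi^k\Delta_r$ is isotopic to $\phi^k\Delta_{r-2j}$, which is disjoint from $\phi^kL_1$. So $A_0(\phi^k\Delta_r)=0$. Let $A=A_t$ for a generic $t$. By \eqref{eq:twist} and \eqref{eq:semi},
\begin{equation}\label{eq:A}
A\ne0,\qquad T^{-k}A\text{ is odd},\qquad \dim A(\Delta_r)\le\dim A_\infty(\Delta_r)\le c_0(\dim M_0+\dim M_3).
\end{equation}
Here $c_0$ is independent of $k$ and $E$, since the Viterbo restrictions of the $\Delta_r$ to $T^*L_0$ and $T^*L_3$ are fixed twisted complexes of cotangent fibers.

Let $k\ge1$. We claim that $M_0,M_1,M_3$ are all nonzero. If $M_1=0$, then $A_0=0$ and $E$ is not global. If $M_0=0$, then $A_\infty$ and hence $A$ are odd, which contradicts Lemma \ref{lemma:odd} applied to $T^{-k}A$. If $M_3=0$, then $A$ is even. Since $T^{-k}A$ is built from $A$, $L_0$ and $L_2$, it is both even and odd, which is again a contradiction. By Lemma \ref{lemma:dominant}, every global module is therefore dominant, and $d(Z_k)<\infty$ by Lemma \ref{lemma:exist}.

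Now fix $D$ and suppose that $d(Z_k)\le D$. Let $E$ be indecomposable and dominant with $\dim\Hom(E,E)\le D$. By Lemmas \ref{lemma:dominant} and \ref{lemma:split}, $E$ is global. By Lemma \ref{lemma:cap}(3), $\dim M_0$ and $\dim M_3$ are at most $\sqrt D$. So the module $A$ in \eqref{eq:A} satisfies the conditions of Lemma \ref{lemma:finite} with $c=2c_0\sqrt D$. This can happen for only finitely many $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lemma:boundary} and \ref{lemma:ball}, the $B_k$ are Weinstein balls with the same contact boundary $\partial_+C$. They fall into finitely many diffeomorphism classes relative to the boundary, since the group $\Theta_{2n}$ of homotopy spheres is finite \cite{KM}. Within one class, the homotopy classes of almost complex structures relative to the boundary differ by elements of $\pi_{2n}(SO(2n)/U(n))$. This group is finite. Indeed, $\pi_{2n}SO(2n)$ is finite, and $\pi_{2n-1}U(n)=\Z$ injects into $\pi_{2n-1}SO(2n)$, as one sees from the Euler class. Hence there is an infinite set $I$ of positive integers such that the $B_k$, $k\in I$, have the same formal data relative to the boundary. By Proposition \ref{prop:d}, we may shrink $I$ to an infinite set on which the numbers $d(Z_k)$ are pairwise distinct.

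Let $W_{\rm flex}$ be a flexible Weinstein structure on $W$ in the class of $J$ \cite[Theorem 13.1]{CE}. For $k\in I$, form the boundary connected sum $W_k=B_k\,\natural\,W_{\rm flex}$, using the same ball in $\partial_+C$ for all $k$. These domains have the same contact boundary and the same formal data relative to it. Summing with a ball changes neither the diffeomorphism type nor the homotopy class of $J$. So we may view the $W_k$ as Weinstein structures on $W$ satisfying (1) and (2).

By (W4), $\cW(W_k)$ is Morita equivalent to $\cW(Z_k)$. Therefore the numbers $d(W_k)=d(Z_k)$ are pairwise distinct, and (3) follows from (W5).
\end{proof}

Corollary \ref{cor:ball} is the case $W=D^{2n}$. The almost contact class is the standard one because the ball carries a unique almost complex structure up to homotopy.

\end{document}
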